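\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf Bounded harmonic functions on horospheres\\[2pt]
of closed negatively curved manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent
{\it Abstract.} By a theorem of Kaimanovich, almost every horosphere in the universal cover of a closed negatively curved manifold has only constant bounded harmonic functions. We show that ``almost every'' can be replaced by ``every'' in dimension three and in no higher dimension. In dimension three all horospheres are conformally equivalent to the plane. In each dimension $n\ge4$ we construct an open set of negatively curved metrics on a closed manifold for which some horosphere carries a non-constant bounded harmonic function. The pinching constant can be any number below $(n-3)^2/(n-2)^2$. For these metrics no horosphere satisfies the scale-invariant Harnack inequality.

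\section{\sc Introduction}

A bounded harmonic function on Euclidean space is constant, and a Riemannian manifold with the same property is called {\it Liouville}. The horospheres of a symmetric space of negative curvature are nilpotent Lie groups with left-invariant metrics, so all of them are Liouville. It is natural to ask how much of this survives in variable curvature.

Let $(M,g)$ be a closed manifold of negative sectional curvature, and give each horosphere of its universal cover the induced metric. Horospheres have bounded geometry and polynomial volume growth. This alone does not make them Liouville, as two copies of $\R^3$ joined by a neck show. However, they are also the leaves of the strong stable foliation of the geodesic flow. The entropy theory of Kaimanovich \cite{Ka}, developed in detail by Lessa \cite{Le}, shows that {\it almost every} horosphere is Liouville, with respect to any harmonic measure of this foliation. That leaves open whether {\it every} horosphere is Liouville. Since each leaf is dense, each horosphere contains almost isometric copies of arbitrarily large pieces of all the others, so one might expect a positive answer. Our main result is that the answer is negative.

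\begin{theorem}\label{main}
Let $n\ge4$ and $0<\alpha<\bigl(\frac{n-3}{n-2}\bigr)^2$. There exist a closed $n$-manifold $M$, a metric $g_*$ on $M$ with sectional curvatures in $[-1,-\alpha]$, and a $C^0$ neighbourhood $\UU$ of $g_*$ such that, for every negatively curved metric $g\in\UU$, some horosphere in the universal cover of $(M,g)$ carries a non-constant bounded harmonic function.
\end{theorem}

Thus there are strictly $1/4$-pinched examples in every dimension $n\ge5$, and the pinching constant may tend to $1$ as $n\to\infty$. We do not know whether the bound on $\alpha$ is optimal. For the metric $g_*$ itself the exceptional horospheres form a large family.

\begin{theorem}\label{many}
In Theorem \ref{main} one can arrange that the universal cover of $(M,g_*)$ contains a complete totally geodesic hypersurface $P$ with the following property: for Lebesgue almost every unit vector tangent to $P$, the horosphere determined by this vector is not Liouville.
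\end{theorem}

The restriction $n\ge4$ is necessary. For $n=2$ horospheres are lines, and for $n=3$ we have the following.

\begin{theorem}\label{three}
Let $M$ be a closed negatively curved $3$-manifold. On every horosphere of its universal cover Brownian motion is recurrent. In particular, every horosphere is conformally equivalent to the complex plane, and all positive harmonic functions on it are constant.
\end{theorem}

The intrinsic geometry of horospheres has been studied by Besson, Courtois and Hersonsky. They obtained rigidity results \cite{BCH2} and a uniform Poincar\'e inequality whose constant is a power of the radius \cite{BCH1}. Theorem \ref{main} limits what can be proved in the latter direction. Recall that a manifold satisfies the {\it scale-invariant Harnack inequality} if there is a constant $C$ such that $\sup_{B(p,R)}u\le C\inf_{B(p,R)}u$ for all $p$, all $R>0$ and all positive harmonic functions $u$ on $B(p,2R)$. It follows from volume doubling together with the $L^2$ Poincar\'e inequality on balls with constant $CR^2$ (see \cite{SC}).

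\begin{corollary}\label{harnack}
For a negatively curved metric $g\in\UU$, no horosphere satisfies the scale-invariant Harnack inequality. Hence no horosphere satisfies both volume doubling and the scale-invariant Poincar\'e inequality.
\end{corollary}

The examples are obtained from a hyperbolic manifold by multiplying lengths along a totally geodesic hypersurface by a constant $A>1$. Near a lift $P$ of the hypersurface, the Dirichlet form of a horosphere centred on $\partial P$ resembles $\int|x_1|^\beta|\nabla u|^2dx$, where $\beta=(A-1)(n-3)$. When $\beta>1$, the diffusion associated with this model eventually stays on one side of $\{x_1=0\}$. The difficulty is that the other lifts are just as hard to cross as $P$, and they create obstacles at all scales. We construct a family of curves which avoids them at a small cost.

Several ingredients come from earlier work. Deforming a hyperbolic metric in a wide totally geodesic collar follows Gromov and Thurston \cite{GT}. The criterion for the failure of the Liouville property is Grigor'yan's \cite{Gr}. Curves that avoid sparse holes at many scales are familiar from the study of carpets, see e.g. \cite{MTW}. The proof of Theorem \ref{three} combines geometrization with a modulus estimate in the spirit of Cannon and Swenson \cite{CS} and of Bonk and Kleiner \cite{BK}.

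Section 2 collects standard facts. In section 3 we compare a horosphere with a Lipschitz graph in the upper half-space and prove Theorem \ref{three}. Section 4 gives a sufficient condition for the existence of a horosphere that is not Liouville. In section 5 we construct metrics satisfying this condition and prove the remaining statements.

\section{\sc Preliminaries}

From now on $g$ is a smooth metric of negative sectional curvature on a closed manifold $M$ of dimension $n=m+1\ge3$. We write $X$ for the universal cover, $\Gamma$ for the deck group and $d_g$ for the distance on $X$. Given $\omega\in T^1X$, let $b_\omega$ be the Busemann function which vanishes at the foot point of $\omega$ and decreases with unit speed along the geodesic of $\omega$. The horosphere determined by $\omega$ is $H_\omega=\{b_\omega=0\}$, and its {\it centre} is the forward endpoint of that geodesic. We usually drop the index $\omega$. We use the following facts (see \cite{HI}, \cite{An} and the stable manifold theorem in \cite{HPS}).

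\medskip

(H1) The function $b$ is smooth, $|\nabla b|=1$, and the Hessian of $b$ is bounded by a constant depending only on $g$. The hypersurface $H$ is properly embedded and diffeomorphic to $\R^m$.

(H2) The map $\omega\mapsto b_\omega$ is continuous into $C^\infty_{\rm loc}(X)$. We write $H_j\to H$ when the corresponding Busemann functions converge in this space. Compact pieces of $H$ then embed in $H_j$ by maps converging smoothly to the inclusion. Any sequence of horospheres meeting a fixed compact set has a convergent subsequence.

(H3) The strong stable foliation is minimal. Thus, for any two horospheres $H,H'$ there are $\gamma_j\in\Gamma$ with $\gamma_jH\to H'$.

\medskip

Let $\pi:X\to H$ be the projection along the gradient lines of $b$, so that $d_g(p,\pi(p))=|b(p)|$. By (H1), the diffeomorphism $(\pi,b):\{|b|\le a\}\to H\times[-a,a]$ and its inverse have derivatives bounded in terms of $a$ and $g$. Hence, for Lipschitz functions $u$ and measurable functions $F\ge0$ on $H$,
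\begin{equation}\label{slab}
\int_{\{|b|\le a\}}|\nabla(u\circ\pi)|^2\le C_a\int_H|\nabla u|^2,
\qquad
\int_HF\le C\int_{\{|b|\le1\}}F\circ\pi .
\end{equation}

The next lemma is a form of the criterion of two disjoint massive sets \cite{Gr}.

\begin{lemma}\label{massive}
Let $f_+,f_-\ge0$ be bounded continuous subharmonic functions on $H$, neither identically zero, with $f_+f_-=0$. Then $H$ is not Liouville.
\end{lemma}

\begin{proof}
Normalize so that $\sup f_\pm=1$. Then $f_+\le1-f_-$. Solve the Dirichlet problem with boundary values $f_+$ on an exhaustion of $H$ by smooth bounded domains. The solutions lie between $f_+$ and $1-f_-$, so a subsequence converges to a harmonic function $U$ with $f_+\le U\le1-f_-$. Clearly $\sup U=1$ and $\inf U=0$.
\end{proof}

\section{\sc Horospheres in the upper half-space}

\subsection{\sc The height function}

In this section and the next, $M$ also carries a metric $g_0$ of constant curvature $-1$. So $X=\Hy^n$, and for some $\Lambda\ge1$ we have
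\begin{equation}\label{bilip}
\Lambda^{-2}g_0\le g\le\Lambda^2g_0 .
\end{equation}
The distance of $g_0$ is denoted by $d_0$. Horospheres and Busemann functions always refer to $g$. By the Morse lemma (see \cite[Chapter III.H]{BH}) the two metrics have the same ideal boundary, and a $g$-ray and a $g_0$-ray with the same endpoints are within a uniformly bounded Hausdorff distance.

Fix a horosphere $H=\{b=0\}$. Use upper half-space coordinates $p=(x,y)\in\R^m\times(0,\infty)$ for $g_0$ in which the centre of $H$ is $\infty$. The Euclidean norm is denoted by $|\cdot|$. The functions $\log y$ and $\log|p-(c,0)|$, $c\in\R^m$, are $1$-Lipschitz for $d_0$, and $d_0((x,y),(x',y))\le|x-x'|/y$. The letter $C$ stands for positive constants that do not depend on $H$, nor on the points and functions involved.

Let $p_i=(x,y_i)$ with $y_1\le y_2$. The point $p_2$ lies at a bounded distance from the $g$-ray joining $p_1$ to $\infty$, and $b$ decreases with unit speed along that ray. Therefore
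\begin{equation}\label{morse}
d_g(p_1,p_2)-C\le b(p_1)-b(p_2)\le d_g(p_1,p_2),
\end{equation}
and in particular
\begin{equation}\label{vert}
\Lambda^{-1}\log(y_2/y_1)-C\le b(x,y_1)-b(x,y_2)\le\Lambda\log(y_2/y_1).
\end{equation}
It follows that every vertical line meets $H$. Define the {\it height function} $\rho(x)$ to be the Euclidean distance from $(x,0)$ to $H$. It is $1$-Lipschitz.

\begin{lemma}\label{height}
We have $\rho>0$ and $|b(x,\rho(x))|\le C$ on $\R^m$. The sets $H\cap\{|p|\le R\}$ are compact.
\end{lemma}

\begin{proof}
Suppose that $(x',y')\in H$ and $\max\{|x-x'|,y'\}\le y$. Then $b(x',y)\le C$ by \eqref{vert}, and so $b(x,y)\le C$. If $\rho(x)=0$, this holds for all $y>0$, which contradicts \eqref{vert} as $y\to0$. Thus $\rho>0$, and $H$ is closed in $\R^n$. Taking for $(x',y')$ a point of $H$ nearest to $(x,0)$ gives $b(x,\rho(x))\le C$. The vertical line over $x$ meets $H$ at a height at least $\rho(x)$, so \eqref{vert} also gives $b(x,\rho(x))\ge-C$.
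\end{proof}

Combining the lemma with \eqref{vert}, we obtain
\begin{equation}\label{above}
\Lambda^{-1}\log\frac y{\rho(x)}-C\le-b(x,y)\le\Lambda\log\frac y{\rho(x)}+C
\qquad\text{if } y\ge\rho(x),
\end{equation}
\begin{equation}\label{near}
C_a^{-1}\le y/\rho(x)\le C_a\qquad\text{if } |b(x,y)|\le a .
\end{equation}

\begin{lemma}\label{transfer}
Let $u$ be a compactly supported Lipschitz function on $H$. There is $\lambda\in[1,2]$ such that $v(x)=u\bigl(\pi(x,\lambda\rho(x))\bigr)$ is a compactly supported Lipschitz function on $\R^m$ with
$$\int_{\R^m}\rho^{2-m}|\nabla v|^2\,dx\le C\int_H|\nabla u|^2 .$$
\end{lemma}

\begin{proof}
Write $v_\lambda$ for this function, and set $\tilde u=u\circ\pi$. By \eqref{above}, $|b|\le C$ on the layer $S=\{\rho(x)\le y\le2\rho(x)\}$. So $\pi$ moves the points of $S$ by a bounded distance, and $v_\lambda$ has compact support and is Lipschitz. For almost all $(x,\lambda)$ we have $|\nabla v_\lambda(x)|\le3|\nabla_e\tilde u(x,\lambda\rho(x))|$, where $\nabla_e$ is the Euclidean gradient. The substitution $y=\lambda\rho(x)$ gives
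$$\int_1^2\!\int_{\R^m}\rho^{2-m}|\nabla v_\lambda|^2\,dx\,d\lambda\le C\int_Sy^{1-m}|\nabla_e\tilde u|^2\,dx\,dy .$$
The last integral is the $g_0$-energy of $\tilde u$ on $S$. Now apply \eqref{bilip} and \eqref{slab}.
\end{proof}

\subsection{\sc Parabolicity}

\begin{proposition}\label{parabolic}
There are compactly supported Lipschitz functions $u_k$ on $H$, equal to $1$ on sets which exhaust $H$, such that $\int_H|\nabla u_k|^m\to0$.
\end{proposition}

\begin{proof}
On $\{|b|\le1\}$ the projection $\pi$ changes $y$ and $|p|$ by bounded factors. The volume element of $g_0$ is $y^{-m-1}dx\,dy$. Hence \eqref{slab} and \eqref{near} give
$$\int_{H\cap\{|p|\le R\}}y^m\le C\int_{|x|\le CR}\int_{\{y:\,|b(x,y)|\le1\}}\frac{dy}y\,dx\le CR^m .$$
Let $u_k$ be $1$ for $|p|\le2^k$, be $0$ for $|p|\ge2^{2k}$, and equal $2-k^{-1}\log_2|p|$ in between. Its support in $H$ is compact by Lemma \ref{height}, and $|\nabla u_k|\le Cy/(k|p|)$. Each of the $k$ regions $2^j\le|p|\le2^{j+1}$, $k\le j<2k$, contributes at most $Ck^{-m}$ to the integral. So $\int_H|\nabla u_k|^m\le Ck^{1-m}$.
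\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Passing to a double cover, we may assume that $M$ is orientable. It is irreducible, and its fundamental group is infinite and contains no $\Z^2$. By Perelman's geometrization theorem (see \cite{MT}), $M$ carries a hyperbolic metric. Proposition \ref{parabolic} with $m=2$ says that all compact subsets of $H$ have zero capacity. This is equivalent to the recurrence of Brownian motion, and to the constancy of all positive superharmonic functions \cite[Theorem 5.1]{Gr}. In particular $H$ is not conformally a disc. Since it is diffeomorphic to $\R^2$, it is conformally the plane.
\end{proof}

\section{\sc Walls and bounded harmonic functions}

\subsection{\sc Wall systems}

A {\it wall system of separation $D>0$} is a non-empty $\Gamma$-invariant family $\PP$ of $g_0$-totally geodesic hyperplanes in $\Hy^n$, called {\it walls}, any two of which are at $d_0$-distance at least $D$. Such a family is locally finite. Given $A>1$ and $\Lambda,L\ge1$, we say that $g$ is {\it $(A,\Lambda,L)$-adapted} to $\PP$ if \eqref{bilip} holds and

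\medskip

(a) $g\le g_0$ at all points at $d_0$-distance at least $L$ from every wall;

(b) $d_g(p,q)\ge A\,d_0(p,q)$ whenever $p$ and $q$ lie on the same wall.

\medskip

This section is devoted to the following result.

\begin{theorem}\label{criterion}
Let $n\ge4$, $A>\frac{n-2}{n-3}$ and $\Lambda,L\ge1$. There is $D=D(n,A,\Lambda,L)$ such that, whenever the negatively curved metric $g$ is $(A,\Lambda,L)$-adapted to a wall system of separation $D$, some horosphere of $g$ is not Liouville.
\end{theorem}

We have $m\ge3$, and the assumption on $A$ means that
\begin{equation}\label{delta}
(A-1)(m-2)=1+2\delta\quad\text{with }\delta>0 .
\end{equation}
Choose $D$ so large that the number $\theta=32e^{2L}/\cosh D$ satisfies
\begin{equation}\label{theta}
\theta\le\frac1{20},\qquad\frac{\Lambda^2\log2}{\log(1/\theta)}\le\delta .
\end{equation}
From now on the constants $C$ may depend on these data as well.

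Fix a wall $P$ and a horosphere $H$ centred at a point of $\partial P$. Write $x=(t,z)\in\R\times\R^{m-1}$. We choose the coordinates of section 3 so that $P=\{t=0\}$ and the point $(x,y)=(0,1)$ lies on $H$. The signed $d_0$-distance $r$ to $P$ is then given by $\sinh r=t/y$. Set
$$\rho_0(z)=\rho(0,z),\qquad d\nu=\rho_0(z)^{1-m}dz,\qquad Q(t,z)=\{w\in\R^m:|w-(t,z)|\le|t|/2\}.$$

\subsection{\sc A weighted inequality}

The main step is to show that a function of small energy is small at many points on each side of $P$.

\begin{proposition}\label{hardy}
There is a constant $C_1$ with the following property. Let $v$ be a compactly supported Lipschitz function on $\R^m$, and let $\ell\ge1$ and $T>0$. There are measurable maps $w^+,w^-$, defined for almost every $z$ with $|z|\le T$, such that
\begin{equation}\label{points}
w^\pm(z)\in Q(\pm\ell\rho_0(z),z),\qquad\rho(w^\pm(z))\le C_1\rho_0(z),
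\end{equation}
and
$$\int_{|z|\le T}|v(w^\pm(z))|^2\,d\nu(z)\le C_1\ell^{-\delta}\int_{\R^m}\rho^{2-m}|\nabla v|^2\,dx .$$
\end{proposition}

We first describe the obstacles. A wall $P_i\ne P$ has no ideal point in common with $P$, so it is a Euclidean hemisphere. Denote its centre by $(c_i,0)$ and its radius by $e^{-L}s_i$, and let $t_i$ be the first coordinate of $c_i$. Let $B_i\subset\R^m$ be the open ball with centre $c_i$ and radius $s_i$. We write $2B_i$ and $4B_i$ for the concentric balls of radii $2s_i$ and $4s_i$. The usual formulae for the distance between disjoint hyperplanes give
$$\cosh D\le\frac{e^L|t_i|}{s_i},\qquad
\cosh D\le\frac{\bigl|e^{2L}|c_i-c_j|^2-s_i^2-s_j^2\bigr|}{2s_is_j}\quad(i\ne j).$$
If $s_j\le s_i$ and $4B_i$ meets $4B_j$, the last numerator is at most $64e^{2L}s_i^2$. Thus
\begin{equation}\label{small}
s_i\le\theta|t_i|,
\end{equation}
\begin{equation}\label{sparse}
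s_j\le\theta s_i\quad\text{if } i\ne j,\ s_j\le s_i\text{ and }4B_i\cap4B_j\ne\emptyset .
\end{equation}
We call $B_i$ a {\it hole} if $\rho(c_i)\le2s_i$.

\begin{lemma}\label{heights}
Let $\tau=|t|/\rho_0(z)\ge1$ and $w\in Q(t,z)$. Then
$$C^{-1}\tau^{-\Lambda^2}|t|\le\rho(w)\le3|t| .$$
If $w$ lies in no hole, then $\rho(w)\le C\tau^{1-A}\rho_0(z)$.
\end{lemma}

\begin{proof}
Since $\rho$ is $1$-Lipschitz, $\rho(w)\le\rho_0(z)+\frac32|t|\le3|t|$. Apply \eqref{morse}, \eqref{bilip} and (b) to the two points of $P$ above $(0,z)$ at heights $\rho_0(z)$ and $3|t|$. The second of them is within $d_0$-distance $1$ of $(w,3|t|)$. Using Lemma \ref{height}, we get
\begin{equation}\label{top}
A\log\tau-C\le-b(w,3|t|)\le\Lambda\log\tau+C .
\end{equation}
The right inequality and \eqref{above} give the lower bound for $\rho(w)$.

Now suppose that $w$ lies in no hole, and consider the segment $I=\{(w,y):\rho(w)\le y\le3|t|\}$. If a point $(w,y)\in I$ were at $d_0$-distance less than $L$ from some $P_i$, we would have $|(w,y)-(c_i,0)|<s_i$. Then $w\in B_i$ and $\rho(c_i)\le y+|w-c_i|<2s_i$, so $w$ would lie in a hole. Next, a point of $I$ at $d_0$-distance less than $L$ from $P$ has $y\ge|t|/(2\sinh L)$, and such points form a segment of bounded length. By (a), the $g$-length of $I$ is therefore at most $\log(3|t|/\rho(w))+C$. On the other hand, by \eqref{top} and Lemma \ref{height}, $b$ changes along $I$ by at least $A\log\tau-C$. Hence $\rho(w)\le C\tau^{-A}|t|$.
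\end{proof}

The next lemma moves straight lines off the holes. We write $J\Psi$ for the absolute value of the Jacobian determinant of $\Psi$.

\begin{lemma}\label{push}
Let $B_1,\dots,B_N$ be distinct holes. There are a finite set $F\subset\R^m$ and an injective, locally bi-Lipschitz map
$$\Psi:\R^m\setminus F\longrightarrow\R^m\setminus(B_1\cup\dots\cup B_N)$$
such that $\Psi(x)\in Q(x)$ for all $x\notin F$, and
$$\|D\Psi(x)\|^2\le C\tau^\delta J\Psi(x)$$
for almost every $x=(t,z)$ with $\tau=|t|/\rho_0(z)\ge1$. The constant $C$ does not depend on the chosen holes.
\end{lemma}

\begin{proof}
Order the holes so that $s_1\ge\dots\ge s_N$. Let $\psi_i$ be the identity outside $4B_i$, and set
$$\psi_i(c_i+\sigma e)=c_i+(2s_i+\sigma/2)\,e\qquad(|e|=1,\ 0<\sigma<4s_i).$$
This is a locally bi-Lipschitz bijection from $\R^m\setminus\{c_i\}$ onto the complement of the closure of $2B_i$. It maps $4B_i\setminus\{c_i\}$ into $4B_i$ and moves points by at most $2s_i$. Inside $4B_i$ the singular values of $D\psi_i$ are $1/2$ and $\mu=2s_i/\sigma+1/2\ge1$, the latter with multiplicity $m-1\ge2$. Hence
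\begin{equation}\label{one}
\|D\psi_i\|^2=\mu^2\le\mu^{m-1}=2J\psi_i\quad\text{on }4B_i\setminus\{c_i\}.
\end{equation}

Let $\Psi=\psi_N\circ\dots\circ\psi_1$. It is defined outside a set $F$ of at most $N$ points, and it is injective and locally bi-Lipschitz. For $x=(t,z)\notin F$ put $x_0=x$ and $x_i=\psi_i(x_{i-1})$. Call $i$ {\it active} if $x_{i-1}\in4B_i$. If $i<j$ are consecutive active indices, then $x_i=x_{j-1}\in4B_i\cap4B_j$, so $s_j\le\theta s_i$ by \eqref{sparse}. Consequently, for an active $j$,
\begin{equation}\label{move}
|x_k-x_{j-1}|\le\frac{2s_j}{1-\theta}\le3s_j\qquad(k\ge j).
\end{equation}

Suppose that $\Psi(x)\in B_i$. Since $x_i\notin2B_i$, there is a least $j>i$ with $x_j\in2B_i$. This index is active and $4B_j$ meets $2B_i$, so $s_j\le\theta s_i$. But $x_{j-1}\notin2B_i$, and \eqref{move} gives $|\Psi(x)-x_{j-1}|<s_i$. This contradiction shows that $\Psi$ avoids the holes.

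If there are no active indices, then $\Psi(x)=x$. Otherwise let $i$ be the first one. Then $x\in4B_i$, and \eqref{small} gives $|t|\ge(\theta^{-1}-4)s_i\ge16s_i$. By \eqref{move}, the point $\Psi(x)$ and the centres $c_j$ with $j$ active lie within $7s_i$ of $x$, so they belong to $Q(x)$.

Finally let $\tau\ge1$, and let $k\ge1$ be the number of active indices. For each active $j$, Lemma \ref{heights} and the definition of a hole give
$$C^{-1}\tau^{-\Lambda^2}|t|\le\rho(c_j)/2\le s_j\le|t| .$$
Thus $\theta^{k-1}\ge C^{-1}\tau^{-\Lambda^2}$, and $2^k\le C\tau^\delta$ by \eqref{theta}. The same bound is trivial for $k=0$. By \eqref{one} and the chain rule, $\|D\Psi\|^2\le2^kJ\Psi$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hardy}]
Choose a ball $B\subset\R^m$ centred at $0$ which contains $\supp v$ and all the sets $Q(\pm\ell\rho_0(z),z)$ with $|z|\le T$. Only finitely many holes meet $B$. Indeed, by \eqref{small} their centres and radii are bounded, their radii are bounded below because $\rho$ is positive and continuous, and $\PP$ is locally finite. Let $\Psi$ be given by Lemma \ref{push} for these holes. A point of $B$ in the image of $\Psi$ then lies in no hole at all. Set
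$$w^\pm(z)=\Psi(\pm\ell\rho_0(z),z).$$
Lemmas \ref{heights} and \ref{push} give \eqref{points}.

We treat the sign $+$; the other is identical. Let $x=(t,z)$ satisfy $\tau=t/\rho_0(z)\ge\ell$ and $\Psi(x)\in\supp v$. By Lemma \ref{heights} and \eqref{delta},
$$\rho(\Psi(x))^{2-m}\ge C^{-1}\rho_0(z)^{2-m}\tau^{1+2\delta}.$$
Put $E=\rho^{2-m}|\nabla v|^2$. Together with Lemma \ref{push}, the last inequality shows that almost everywhere on $\{\tau\ge\ell\}$
$$|\partial_t(v\circ\Psi)|^2\le C\rho_0(z)^{m-2}\,\tau^{-1-\delta}\,(E\circ\Psi)\,J\Psi .$$
For almost every $z$ the line $\R\times\{z\}$ misses $F$. On such a line $v\circ\Psi$ is locally Lipschitz, and it vanishes for large $t$ because $\Psi(x)\in Q(x)$. Since
$$\int_{\ell\rho_0(z)}^\infty\rho_0(z)^{m-2}\tau^{-1-\delta}\,dt=\delta^{-1}\ell^{-\delta}\rho_0(z)^{m-1},$$
the Cauchy--Schwarz inequality yields
$$|v(w^+(z))|^2\rho_0(z)^{1-m}\le C\ell^{-\delta}\int_{\ell\rho_0(z)}^\infty(E\circ\Psi)\,J\Psi\,dt .$$
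Integrate in $z$. As $\Psi$ is injective, the area formula bounds the resulting double integral by $\int E\,dx$.
\end{proof}

\subsection{\sc Passing to a limit horosphere}

Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Set $V=\chi(r)$, a smooth function on $X$. Let $\Gamma_P$ be the subgroup of $\Gamma$ preserving $P$, its orientation and each of its sides. It preserves $r$ and $V$. It acts cocompactly on $P$, because $\Gamma$ is cocompact and $\PP$ is locally finite.

\begin{lemma}\label{barrier}
There is $\eta>0$ with the following property. Let $H'$ be a horosphere, and let $h:H'\to[0,1]$ solve $\Delta h=Vh$, where $\Delta$ is the Laplacian of $H'$. Suppose that there are points $p^\pm\in H'$ with $\pm r(p^\pm)>0$ and $h(p^\pm)\ge1-\eta$. Then $H'$ is not Liouville.
\end{lemma}

\begin{proof}
Let $q\in H'\cap P$ and $\psi=d_g(q,\cdot)^2$. On the relatively compact set $W=H'\cap\{\psi<\Lambda^{-2}\}$ we have $V=1$. By (H1) and the curvature bounds, $\Delta\psi\le C_2$ on $W$, with $C_2>0$ independent of $H'$ and $q$. The function
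$$\bar h=1-\frac{\Lambda^{-2}-\psi}{C_2+1}$$
equals $1$ on $\partial W$ and satisfies $\Delta\bar h\le C_2/(C_2+1)\le\bar h$ in $W$. By the maximum principle $h\le\bar h$ there. Thus $h\le1-3\eta$ on $H'\cap P$, where $3\eta=\Lambda^{-2}/(C_2+1)$.

Let $f_\pm$ equal $\max\{h-1+2\eta,0\}$ on $H'\cap\{\pm r>0\}$ and $0$ elsewhere. These functions vanish near $H'\cap P$. They are subharmonic because $h$ is, and $f_\pm(p^\pm)>0$. Lemma \ref{massive} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
{\it Step 1. Large pieces of the wall.} Let $T\ge1$ and $|z|\le4T$. Since $(0,1)\in H$, we have $\rho_0(z)\le5T$. The points at height $5T$ above $0$ and above $(0,z)$ are within $d_0$-distance $1$ of each other. Applying \eqref{vert} to the first and \eqref{above} to the second gives
\begin{equation}\label{scale}
C^{-1}T^{-\Lambda^2}\le\rho_0(z)/T\le CT^{-1/\Lambda^2}\qquad(|z|\le4T).
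\end{equation}
In particular $\nu_T=\nu(\{|z|\le T\})$ grows at most polynomially. So there are a constant $C_3$ and a sequence $T_j\to\infty$ with
\begin{equation}\label{double}
\nu_{4T_j}\le C_3\,\nu_{T_j}.
\end{equation}

Fix a smooth function $\varphi:\R^{m-1}\to[0,1]$ which equals $1$ for $|z|\le2$ and $0$ for $|z|\ge3$. Set $V_T=V\varphi(z/T)$. Consider a point $((t,z),y)$ at which $|b|$ and $|r|$ are bounded by given constants. Then $|t|\le Cy$, so $|b((0,z),y)|\le C$, and $y$ is comparable with $\rho_0(z)$ by \eqref{near}. By \eqref{scale}, for large $T$ the support of $V_T$ in $H$ therefore lies in $\{|p|\le4T\}$, and the points of $\{|b|\le1\}$ that project into it have $|z|\le4T$. Now \eqref{slab} gives
\begin{equation}\label{mass}
\int_HV_T\le C\int_{|z|\le4T}\int_{\rho_0(z)/C}^{C\rho_0(z)}\int_{|t|\le Cy}\frac{dt\,dy\,dz}{y^{m+1}}\le C\nu_{4T}.
\end{equation}

{\it Step 2. Approximate solutions.} For large $T$ choose a smooth bounded domain $\Omega_T\subset H$ containing $H\cap\{|p|\le4T\}$. Let $u_T$ minimize
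$$\int_{\Omega_T}|\nabla u|^2+V_T(1-u)^2$$
over $W^{1,2}_0(\Omega_T)$. Then $u_T$ is smooth up to the boundary, $0\le u_T\le1$, and $h_T=1-u_T$ solves $\Delta h_T=V_Th_T$ in $\Omega_T$. Extend $u_T$ by zero. Comparison with $u=0$ and \eqref{mass} show that $\int_H|\nabla u_T|^2\le C\nu_{4T}$.

Apply Lemma \ref{transfer} to $u_T$, obtaining $\lambda$ and $v$. Then apply Proposition \ref{hardy} to $v$ with a parameter $\ell\ge1$. For almost every $|z|\le T$ we get two points
$$p^\pm(z)=\pi\bigl(w^\pm(z),\lambda\rho(w^\pm(z))\bigr)\in H .$$
Call $z$ {\it $(T,\ell)$-good} if $|z|\le T$, both points are defined, and $h_T(p^\pm(z))\ge1-\eta$ for both signs. By Chebyshev's inequality,
\begin{equation}\label{bad}
\nu\bigl(\{|z|\le T:\ z\text{ is not $(T,\ell)$-good}\}\bigr)\le C_4\,\ell^{-\delta}\nu_{4T},
\end{equation}
where $C_4$ is independent of $T$ and $\ell$.

Let $q(z)=((0,z),\rho_0(z))\in P$. By \eqref{points}, the value of $\pm\sinh r$ at $(w^\pm,\lambda\rho(w^\pm))$ is at least $\ell/(4C_1)$. By Lemma \ref{heights}, the distance from this point to $q(z)$ is bounded in terms of $\ell$. The projection $\pi$ moves it by at most $C$. So there is $\ell_0$ such that, for $\ell\ge\ell_0$,
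\begin{equation}\label{sides}
\pm r(p^\pm(z))\ge1,\qquad d_g(p^\pm(z),q(z))\le R_\ell,
\end{equation}
with $R_\ell$ independent of $T$ and $z$.

\medskip

{\it Step 3. The limit.} We prove the following.

\medskip

\noindent
{\bf Claim.} {\it Fix $\ell\ge\ell_0$. Let $T_j\to\infty$ be any sequence, let $z_j$ be $(T_j,\ell)$-good, and let $\gamma_j\in\Gamma_P$. If the sequence $\gamma_jq(z_j)$ is bounded and $\gamma_jH\to H'$, then $H'$ is not Liouville.}

\medskip

By \eqref{scale}, $\rho_0(z_j)/T_j\to0$. Hence, for each fixed $R$ and all large $j$, the $g$-ball of radius $R$ about $q(z_j)$ lies in $\{|p|\le2T_j\}$. On this ball $V_{T_j}=V$, and its intersection with $H$ lies in $\Omega_{T_j}$. Thus, on the part of $\gamma_jH$ inside any given bounded subset of $X$, the function $h_{T_j}\circ\gamma_j^{-1}$ solves $\Delta h=Vh$ for all large $j$. These functions take values in $[0,1]$. By (H2) and interior Schauder estimates, a subsequence converges locally in $C^2$ to a solution $h:H'\to[0,1]$ of $\Delta h=Vh$. By \eqref{sides} we may also assume that $\gamma_jp^\pm(z_j)\to p^\pm\in H'$. Then $\pm r(p^\pm)\ge1$ and $h(p^\pm)\ge1-\eta$, and the claim follows from Lemma \ref{barrier}.

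To finish, take the sequence $T_j$ of \eqref{double}, and fix $\ell\ge\ell_0$ with $C_3C_4\ell^{-\delta}<1$. By \eqref{bad} there is a $(T_j,\ell)$-good point $z_j$ for every large $j$. Choose $\gamma_j\in\Gamma_P$ so that $\gamma_jq(z_j)$ is bounded. By \eqref{sides} the horospheres $\gamma_jH$ meet a fixed compact set, so a subsequence converges. Its limit is not Liouville.
\end{proof}

\section{\sc Construction of the metrics}

The existence of widely separated walls is well known (cf. \cite{GT}). We include the short proof.

\begin{lemma}\label{arith}
For every $n\ge3$ and $D>0$ there is a closed hyperbolic manifold $\Hy^n/\Gamma$ with a wall system of separation $D$.
\end{lemma}

\begin{proof}
Realize $\Hy^n$ as a sheet of the hyperboloid of the form $-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$. For an integer $k\ge3$, let $\Gamma$ consist of the matrices over $\Z[\sqrt2]$ which preserve the form and the sheet and are congruent to the identity modulo $k$. This is a torsion-free cocompact lattice \cite{Bo}. Let $e$ be the last basis vector, and let $P=e^\perp\cap\Hy^n$.

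Suppose that $\gamma\in\Gamma$ and $\gamma e\ne e$. Put $a=\langle\gamma e,e\rangle\in1+k\Z[\sqrt2]$. The Galois conjugate $\bar\gamma$ preserves a positive definite form and does not fix $e$, so $-1\le\bar a<1$. The norm of $(a-1)/k$ is then a non-zero integer, whence $|a-1|\,|\bar a-1|\ge k^2$ and $|a|\ge k^2/2-1$. Thus $\cosh d_0(P,\gamma P)=|a|\ge k^2/2-1$. For large $k$ the $\Gamma$-orbit of $P$ is the required family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $A_*>1$ and $\epsilon>0$ such that
$$A:=\frac{A_*}{(1+\epsilon)^2}>\frac{n-2}{n-3},\qquad\frac1{(1+\epsilon)A_*^2}>\alpha .$$
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a large number $L_0$, let $f$ be the even function with
$$f(\sigma)=\tfrac12A_*e^{\sigma}+\tfrac12\bigl[A_*-(A_*-A_*^{-1})\chi_0(\sigma-L_0)\bigr]e^{-\sigma}\qquad(\sigma\ge0).$$
Then $f(\sigma)=A_*\cosh\sigma$ for $|\sigma|\le L_0$, and $f(\sigma)=\cosh(|\sigma|+\log A_*)$ for $|\sigma|\ge L_0+1$.

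Let $g_P$ be the hyperbolic metric of a hyperplane $P$. The sectional curvatures of $d\sigma^2+f(\sigma)^2g_P$ lie between
$$-\frac{f''}f\qquad\text{and}\qquad-\frac{1+(f')^2}{f^2}.$$
For $|\sigma|\le L_0$ these numbers are $-1$ and $-1+(1-A_*^{-2})\cosh^{-2}\sigma$. For $|\sigma|\ge L_0$ both are $-1+O(e^{-2L_0})$. Fix $L_0$ so large that all sectional curvatures lie in $[-1-\epsilon,-A_*^{-2}]$.

Put $L=L_0+1+\log A_*$. Choose an odd increasing diffeomorphism $r\mapsto\sigma(r)$ of $\R$ with $\sigma(r)=r-\log A_*$ for $r\ge L$. In Fermi coordinates about $P$ we have $g_0=dr^2+\cosh^2r\,g_P$. The metric
\begin{equation}\label{collar}
\sigma'(r)^2dr^2+f(\sigma(r))^2g_P
\end{equation}
therefore equals $g_0$ for $|r|\ge L$. It lies between $\Lambda_*^{-2}g_0$ and $\Lambda_*^2g_0$ for some $\Lambda_*\ge1$, and it is invariant under all $g_0$-isometries preserving $P$. Note that $A$, $L$ and $\Lambda=(1+\epsilon)^2\Lambda_*$ have been chosen without reference to a lattice.

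Take $D>2L$ at least as large as the constant $D(n,A,\Lambda,L)$ of Theorem \ref{criterion}. Let $M=\Hy^n/\Gamma$ and $\PP$ be given by Lemma \ref{arith}. The closed $L$-neighbourhoods of the walls are disjoint. Define $g_1$ by \eqref{collar} on each of them and by $g_0$ elsewhere. This is a smooth $\Gamma$-invariant metric with curvatures in $[-1-\epsilon,-A_*^{-2}]$. Since \eqref{collar} is even in $r$, each wall is totally geodesic for $g_1$, with induced metric $A_*^2g_P$. Hence $d_{g_1}=A_*d_0$ on each wall.

The metric $g_*=(1+\epsilon)g_1$ has curvatures in $[-1,-\alpha]$. Let $\UU$ be the set of metrics $g$ on $M$ with
$$(1+\epsilon)^{-2}g_*<g<(1+\epsilon)^2g_* .$$
For $g\in\UU$, the multiple $g'=(1+\epsilon)^{-3}g$ satisfies $(1+\epsilon)^{-4}g_1\le g'\le g_1$. So $g'$ is $(A,\Lambda,L)$-adapted to $\PP$. If $g$ is negatively curved, Theorem \ref{criterion} applies to $g'$. Multiplying a metric by a constant changes neither its horospheres nor their harmonic functions.
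\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Apply section 4 to $g=(1+\epsilon)^{-3}g_*$ and a wall $P$. The wall is totally geodesic, and its metric is a constant multiple of $g_P$. Therefore $H\cap P=\{t=0,\ y=1\}$. By \eqref{near}, $\rho_0$ is bounded above and below, so $\nu$ is comparable with Lebesgue measure. By \eqref{bad}, for all large $T$ the points which are not $(T,\ell)$-good form a proportion at most $C\ell^{-\delta}$ of the ball $\{|z|\le T\}$.

Let $N=P/\Gamma_P$, and let $\mu$ be the normalized Liouville measure on $T^1N$. Denote by $\omega(z)\in T^1N$ the image of the unit vector at $((0,z),1)$ pointing to $\infty$. Let $\mu_T$ be the image under $\omega(\cdot)$ of normalized Lebesgue measure on $\{|z|\le T\}$. The horospherical action of $\R^{m-1}$ on the oriented frame bundle of a closed oriented hyperbolic $m$-manifold is uniquely ergodic \cite{Ve}. Hence $\mu_T\to\mu$ as $T\to\infty$.

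For $\ell\ge\ell_0$, let $Z_\ell$ be the set of limits of sequences $\omega(z_j)$, where $T_j\to\infty$ and $z_j$ is $(T_j,\ell)$-good. This set is closed. By the Claim in section 4.3, any lift of a vector in $Z_\ell$ determines a horosphere which is not Liouville. If $K$ is a closed neighbourhood of $Z_\ell$, then by compactness $\omega(z)\in K$ for all $(T,\ell)$-good $z$ once $T$ is large. Thus
$$\mu(K)\ge\limsup_{T\to\infty}\mu_T(K)\ge1-C\ell^{-\delta}.$$
Shrinking $K$ gives $\mu(Z_\ell)\ge1-C\ell^{-\delta}$. The union of the sets $Z_\ell$ over integers $\ell\ge\ell_0$ therefore has full measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{harnack}]
Suppose that a horosphere $H$ satisfies the Harnack inequality with constant $C$. By Theorem \ref{main} there are a horosphere $H'$ and a harmonic function $U$ on it with $\inf U=0$ and $\sup U=1$. By (H3), $\gamma_jH\to H'$ for some $\gamma_j\in\Gamma$. Fix $p\in H'$, $R>0$ and a smooth bounded domain $\Omega\subset H'$ containing the intrinsic ball $B(p,5R)$. Let $\iota_j:\overline\Omega\to\gamma_jH$ be the embeddings given by (H2).

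Let $U_j$ be the harmonic function on $\iota_j(\Omega)$ with boundary values $U\circ\iota_j^{-1}$. It is positive, and $U_j\circ\iota_j\to U$ uniformly. For large $j$ we have $\iota_j(\Omega)\supset B(\iota_j(p),4R)$ and $\iota_j(B(p,R))\subset B(\iota_j(p),2R)$. Since $\gamma_jH$ is isometric to $H$, we obtain in the limit $\sup_{B(p,R)}U\le C\inf_{B(p,R)}U$. Letting $R\to\infty$ gives $1\le0$, a contradiction.
\end{proof}

\end{document}
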